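# The Wulff droplet and the large deviation principle for level sets of the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the level set $\{\varphi\ge h\}$ of the Gaussian free field on $\mathbb Z^d$, $d\ge3$, at any level $h$ other than the critical level $h_*$. We prove a full large deviation principle for the field together with all its macroscopic clusters. From it we obtain the sharp tail of the volume of a finite cluster, and we show that a large finite cluster fills a Euclidean ball. The rate and the droplet are the same at levels $h_*+a$ and $h_*-a$. We also prove a conjecture of Sznitman on an excess of disconnected points. In dimension three we show that the capacity of a finite cluster has exponential tail of rate exactly $(h-h_*)^2/2$.

## 1. Introduction

Let $\varphi$ be the centered Gaussian field on $\mathbb Z^d$, $d\ge3$, whose covariance is the Green function $G$ of simple random walk. *Clusters* are the connected components of $\{\varphi\ge h\}$. We write $\mathcal C_o$ for the cluster of the origin, $\mathcal C_\infty$ for the infinite cluster (possibly empty), and $\theta(h)=\mathbb P[|\mathcal C_o|=\infty]$. The lattice sup-norm ball is $B(x,r)$, and $B_r=B(0,r)$. The Euclidean ball is $\mathbb B_r$, and $v_d=|\mathbb B_1|$.

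### Previous results

*Disconnection.* Sznitman [S15] bounded the probability that a large box is disconnected from the boundary of a larger one. Nitzschner [N18] treated general compact sets, using the solidification estimates of [NS20]. For regular sets the bounds match, by the sharpness theorem of Duminil-Copin, Goswami, Rodriguez and Severo [DGRS23]. Chiarini and Nitzschner [CN20] described the conditioned field, and [CMN26] treats other covariances.

*Holes and density.* Sznitman [S19] found the cost and the nearly spherical shape of a macroscopic hole in the thickened supercritical cluster. In [S21] he treated an excess of disconnected points for random interlacements. He conjectured the corresponding formula for the free field in the introduction of that paper.

*Finite clusters.* Goswami, Rodriguez and Severo [GRS22] found the sharp tail of the radius when $d=3$. For $h\ne h_*$, Panagiotis and Severo [PS22] proved
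$$\mathbb P[n\le|\mathcal C_o|<\infty]\le e^{-cn^{(d-2)/d}}$$
and an exponential bound for the capacity. They left the optimal constants open.

To my knowledge there was no counterpart of Cerf's Wulff theorem and large deviation principle for Bernoulli percolation [C00].

### New results

Fix $h\neq h_*$ and put
$$b=h_*-h,\qquad \vartheta(s)=\theta(h_*-s),\qquad \vartheta_0(s)=\vartheta(s)\mathbf 1_{s>0}.$$
With $2^*=2d/(d-2)$, let
$$\mathcal D=\{f\in L^{2^*}(\mathbb R^d):\nabla f\in L^2\},\qquad I(f)=\frac1{4d}\int|\nabla f|^2 .$$

For a function $w$ on $\mathbb Z^d$ and real $N\geq 1$, set $w^N(x)=w(\lfloor Nx\rfloor)$. Enumerate the dyadic cubes as $K_1,K_2,\dots$. We identify a locally integrable function with its sequence of averages over the $K_j$. This is a point of $\mathbb R^{\mathbb N}$, which carries the product topology. Let $\mathcal M$ be the space of measurable $\rho:\mathbb R^d\to[0,1]$ with the weak-\* topology. It is compact, and is metrized by $\|\rho\|=\sum_j2^{-j}|K_j|^{-1}|\int_{K_j}\rho|$.

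For $a>0$ define
$$\kappa(a)=\min_{0\le g\in H^1_0(\mathbb B_1)}\ \frac{\frac{d-2}{4}v_d\,a^2+I(g)}{\big(\int_{\mathbb B_1}\vartheta(g)\big)^{(d-2)/d}}\in(0,\infty).\tag{1}$$
The minimum is attained, by Rellich's theorem and the upper semicontinuity of $\vartheta$. We abbreviate $\kappa=\kappa(|b|)$.

Let $p_r(x)=\min\{1,(r/|x|)^{d-2}\}$, so that $I(p_r)=\frac{d-2}4v_dr^{d-2}$. An *optimal droplet* is a pair
$$(f,\rho)=\big(g-b\,p_r,\ \vartheta(g)\mathbf 1_{\mathbb B_r}\big)\tag{2}$$
such that $0\le g\in H_0^1(\mathbb B_r)$ is radial and nonincreasing, $\int\rho=1$, and $I(f)=\kappa$. We will see that $\rho>0$ throughout $\mathbb B_r$.

**Theorem 1 (Wulff droplet).** Let $d\ge3$ and $h\ne h_*$. Then
$$\lim_{n\to\infty}n^{-(d-2)/d}\log\mathbb P[n\le|\mathcal C_o|<\infty]=-\kappa(|h-h_*|).$$
Moreover, let $N=n^{1/d}$ and $\eta>0$, and let $O\subset\mathbb R^{\mathbb N}\times\mathcal M$ be an open set containing all optimal droplets. There is $c>0$ such that, for large $n$ and conditionally on $n\le|\mathcal C_o|<\infty$, with probability at least $1-e^{-cN^{d-2}}$,
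$$|\mathcal C_o|\le(1+\eta)n\quad\text{and}\quad\big(\varphi(y+\cdot)^N,\mathbf 1^N_{\mathcal C_o-y}\big)\in O\ \text{ for some }y\in\mathbb Z^d .$$

Thus the field moves exactly to the critical level on a sphere, and the cluster fills the interior with density $\vartheta(g)$. The possible pairs $(r,g)$ depend only on $|h-h_*|$.

We next describe all macroscopic deviations. Let
$$X_N=\Big(\varphi^N,\ \mathbf 1^N_{\mathcal C_\infty},\ \{0\}\cup\{\mathbf 1^N_{\mathcal C}:\mathcal C\text{ a finite cluster}\}\Big).$$
The last coordinate is a compact subset of $\mathcal M$, and we use the Hausdorff metric for it.

Given $f\in\mathcal D$, put $s=b+f$. A measurable set $U\subset\{s>0\}$ is a *chamber* if $s\mathbf 1_U\in W^{1,1}_{\rm loc}$. In that case $\nabla(s\mathbf 1_U)=\mathbf 1_U\nabla f$ a.e. Chambers are the Sobolev version of unions of components of $\{s>0\}$.

A triple $(f,\rho_\infty,F)$ is *admissible* if $f\in\mathcal D$, $F=\{0,\rho_1,\rho_2,\dots\}$, and $\{s>0\}$ can be partitioned, up to null sets, into possibly empty chambers $U_\infty,U_1,U_2,\dots$ such that:

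- **(A1)** $\rho_i=\vartheta(s)$ on $U_i$ and $\sum_i\rho_i\le\vartheta(s)$ a.e., where $i$ ranges over $\{\infty,1,2,\dots\}$.
- **(A2)** $\sum_{i<\infty}|U_i|<\infty$, and $\rho_\infty=0$ if $h>h_*$.

**Theorem 2 (large deviation principle).** Let $d\ge3$ and $h\ne h_*$. Then $X_N$ satisfies the large deviation principle at speed $N^{d-2}$. The rate function $J$ is good. It equals $I(f)$ on admissible triples and $+\infty$ elsewhere.

**Corollary 3 (Sznitman's conjecture).** Let $h<h_*$ and $1-\theta(h)\le\nu<1$. Let $\mathcal A_N$ be either $\mathcal C_\infty$ or the component of $S_{2N}=\{|x|_\infty=2N\}$ in $\{\varphi\ge h\}\cup S_{2N}$. Then, along the integers,
$$\lim_N\frac{\log\mathbb P\big[|B_N\setminus\mathcal A_N|\ge\nu|B_N|\big]}{N^{d-2}}=-\min\Big\{I(\phi):0\le\phi\in\mathcal D,\ 2^{-d}\!\int_{[-1,1]^d}\!\vartheta_0(b-\phi)\le1-\nu\Big\}.$$

The second choice of $\mathcal A_N$ is the conjecture of [S21]. The infinite-cluster version was left open there even for interlacements.

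**Theorem 4 (capacity).** Let $d=3$ and $h\ne h_*$, and let ${\rm cap}$ be the random walk capacity. Then
$$\lim_{t\to\infty}\frac1t\log\mathbb P\big[|\mathcal C_o|<\infty,\ {\rm cap}(\mathcal C_o)\ge t\big]=-\frac{(h-h_*)^2}{2}.$$

This is the rate of the exactly solvable cable-system model [DPR22], whose critical level is $0$.

We neither use nor prove the expected identity $\theta(h_*)=0$. We also do not claim that the optimal droplet is unique.

### Method

The upper bounds in Theorems 1 and 2 use no counting of interfaces and no solidification estimate. By Gaussian isoperimetry, outside an event of probability $e^{-tN^{d-2}}$, the field is the sum of a *completely typical* field and a function of energy at most $2tN^{d-2}$. This use of isoperimetry goes back to Ben Arous and Ledoux [BL93].

The rest is deterministic. The region where the added function is not locally constant has volume $o(N^{d-1})$, which is too small to form an interface. A compactness argument in the spirit of Ambrosio [A89] then produces the chambers.

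## 2. Tools

Constants $c,C$ may depend on fixed parameters but not on the scales. For $u:\mathbb Z^d\to\mathbb R$ let
$$\mathcal E(u)=\frac1{2d}\sum_{\text{edges }e}|\nabla u(e)|^2 .$$
The Cameron–Martin space of $\varphi$ is $\mathcal H=\{u\in\ell^{2^*}:\mathcal E(u)<\infty\}$, with norm $\mathcal E^{1/2}$. On $\mathcal H$ we have Sobolev's inequality $\|u\|_{2^*}^2\le C\mathcal E(u)$.

**(F1) Sharpness** ([DGRS23], Theorem 1.1 and Corollary 1.2). For each $\varepsilon>0$ there is $\gamma\in(0,1)$ such that, for all large $r$ and uniformly in $|\alpha-h_*|\ge\varepsilon$, the set $\omega=\{\varphi\ge\alpha\}$ has the following properties with probability at least $1-e^{-r^\gamma}$.

- The cluster of $0$ is infinite or has diameter less than $r$.
- If $\alpha<h_*$, then $\omega\cap B_r$ has a component of diameter at least $r/5$, and all its components of diameter at least $r/10$ are connected in $\omega\cap B_{2r}$.

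For $\alpha<h_*$ the infinite cluster is a.s. unique.

**(F2) Regularity.** The function $\theta$ is analytic away from $h_*$ [PS22]. It is upper semicontinuous, being a decreasing limit of continuous functions. Hence $\vartheta$ vanishes on $(-\infty,0)$, is right-continuous at $0$, and is positive, continuous and strictly increasing on $(0,\infty)$.

**(F3) Gaussian inequalities.** If $\mathbb P[\mathcal G]\ge\frac12$, then by Borell's inequality [B75],
$$\varphi\in\mathcal G+\{u\in\mathcal H:\mathcal E(u)\le2T\}\quad\text{outside an event of probability at most } e^{-T}.\tag{3}$$
In particular, functions that are Lipschitz along $\mathcal H$ have Gaussian concentration. The Cameron–Martin formula, with the Cauchy–Schwarz and Chebyshev inequalities, gives
$$\mathbb P[\varphi+u\in A]\le e^{\mathcal E(u)/2}\,\mathbb P[A]^{1/2},\tag{4}$$
$$\mathbb P[\varphi+u\in A]\ge\tfrac12\ \Longrightarrow\ \mathbb P[A]\ge\tfrac14e^{-\mathcal E(u)/2-2\sqrt{\mathcal E(u)}}.\tag{5}$$

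**(F4) Rearrangement** (Pólya–Szegő; Brothers–Ziemer [BZ88]). For $0\le v\in\mathcal D$, the symmetric decreasing rearrangement satisfies $I(v^*)\le I(v)$. Equality forces almost every superlevel set of $v$ to be a ball, up to a null set. If equality holds, $v$ has compact support, and $\nabla v^*\ne0$ a.e. on $\{0<v^*<\operatorname{ess\,sup}v\}$, then $v$ is a translate of $v^*$.

## 3. Typical fields and tame sequences

Let $R=N^q$. Let $\Omega_N$ be the event that:

- every finite cluster meeting $B_{2R}$ has diameter less than $R$;
- there is at most one infinite cluster, and there is none if $h>h_*$.

By (F1) we can fix $q\ge2$ so that $\mathbb P[\Omega_N^c]\le e^{-N^d}$ for large $N$. Put
$$L=\lfloor N^{1/(12d)}\rfloor,\qquad\delta=L^{-2d}.$$
For $z\in L\mathbb Z^d$ let $Q_z=z+[0,L)^d$ and $\widehat Q_z=B(z,10L)$. The box $Q_z$ and its neighbouring boxes lie in $B(z,2L)$.

A vertex $x$ is *long* in $\omega\subset\mathbb Z^d$ if it is connected in $\omega$ to a vertex at sup-distance $L$ from $x$. A cluster with a vertex that is not long has diameter less than $2L$.

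**Lemma 5.** There are numbers $\varepsilon_N\to0$ with $\varepsilon_N\ge\delta$, and events $\mathcal G_N$ with $\mathbb P[\mathcal G_N]\to1$, such that the following holds for all $\psi\in\mathcal G_N$ and $z\in L\mathbb Z^d\cap B_{5R}$.

(a) $|\psi|\le L$ on $\widehat Q_z$, and $|\sum_{Q_z}\psi|\le\varepsilon_NL^d$.

Furthermore, for every $\sigma\in\mathbb R$ and every function $S$ with $|S-\sigma|\le\delta$ on $\widehat Q_z$, the set $\omega=\{\psi+S\ge h_*\}$ satisfies:

(b) The proportion of long vertices in $Q_z$ lies between $\vartheta(\sigma-\varepsilon_N)-\varepsilon_N$ and $\vartheta(\sigma+\varepsilon_N)+\varepsilon_N$.

(c) If $\sigma\le-\varepsilon_N$, then $Q_z$ has no long vertex.

(d) If $\sigma\ge\varepsilon_N$, then $Q_z$ has a long vertex, and all long vertices of $B(z,2L)$ lie in one cluster.

*Proof.* The number of boxes is polynomial in $L$. By a diagonal argument, it suffices to replace $\varepsilon_N$ by a fixed $\varepsilon$, take $z=0$, and show that the failure probability is *negligible*, meaning $O(L^{-k})$ for every $k$.

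Part (a) follows from Gaussian tails, since the average of $\psi$ over $Q_0$ has variance $O(L^{2-d})$. Part (c) follows from (F1) at level $h_*+\varepsilon/2$.

For (b), fix $\alpha\ne h_*$ and let $r=\lfloor L^{1/(4d)}\rfloor$. Let $\tau_x$ be the highest level at which $x$ is connected to distance $r$. By (F1), outside a negligible event, a vertex $x\in Q_0$ is long in $\{\psi\ge\alpha\}$ if and only if $\tau_x\ge\alpha$.

For a bounded Lipschitz function $\chi$, put $Y=L^{-d}\sum_{x\in Q_0}\chi(\tau_x)$. Since $\tau_x$ is 1-Lipschitz for the sup norm on $B(x,r)$, Hölder's and Sobolev's inequalities give
$$|Y(\psi+u)-Y(\psi)|\le Cr^dL^{-d}\sum_{B_{2L}}|u|\le Cr^dL^{1-d/2}\mathcal E(u)^{1/2}\le CL^{-1/4}\mathcal E(u)^{1/2}.$$
So any fixed deviation of $Y$ from its mean has negligible probability.

As $r\to\infty$, $\tau_0$ decreases to a variable $\tau$ with $\mathbb P[\tau\ge\cdot\,]=\theta(\cdot)$, and $\tau$ has no atom at $\alpha$. Approximate $\mathbf 1_{[\alpha,\infty)}$ from above and below by functions $\chi$. It follows that, outside a negligible event, the proportion of long vertices at level $\alpha$ is within any fixed error of $\theta(\alpha)$. Apply this to a sufficiently fine and wide finite set of levels, and use monotonicity and $\theta(-\infty)=1$. This proves (b). Applied at $h_*-\varepsilon/2$, it proves the first half of (d).

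The second half of (d) is not monotone and needs a separate argument. If $\sigma\ge3L$, then $\widehat Q_0\subset\omega$ by (a). Otherwise there is $\alpha\in\delta\mathbb Z\cap[-4L,h_*-\varepsilon/2]$ such that $\omega$ and $\{\psi\ge\alpha\}$ differ in $\widehat Q_0$ only at vertices where $|\psi-\alpha|\le2\delta$.

Each $\psi_x$ has conditional variance $1$ given all other values. So for fixed $\alpha$ and $k$, the probability that $\widehat Q_0$ contains $k$ such vertices is at most $(CL^d\delta)^k=(CL^{-d})^k$.

If there are fewer than $k$, then $\omega=\{\psi+v\ge\alpha\}$ on $\widehat Q_0$, where $v$ is supported on at most $k$ vertices of $\widehat Q_0$ and takes values in $\{0,\pm1\}$. There are at most $(CL^d)^k$ such functions, and each has $\mathcal E(v)\le2k$. By (4) and (F1) with $r=5L$, the conclusion fails for a given pair $(\alpha,v)$ with probability at most $e^{k-L^\gamma/2}$. Sum over $v$ and over the $O(L/\delta)$ values of $\alpha$. As $k$ is arbitrary, the failure probability is negligible. ∎

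Consider deterministic configurations $\varphi_N$, indexed by a sequence $N\to\infty$. We call them *$t$-tame* if
$$\varphi_N=\psi_N+u_N\in\Omega_N,\qquad\psi_N\in\mathcal G_N,\qquad u_N\in\mathcal H,\qquad\limsup_N\frac{\mathcal E(u_N)}{2N^{d-2}}\le t .$$
Inequality (3) and the bound on $\mathbb P[\Omega_N^c]$ give the following principle.

**(T)** *If $\limsup N^{2-d}\log\mathbb P[A_N]\ge-t$, then along a subsequence there is a $t$-tame sequence with $\varphi_N\in A_N$.*

Indeed, for each $k$ there are arbitrarily large $N$ with $\mathbb P[A_N]>e^{-(t+1/k)N^{d-2}}+\mathbb P[\Omega_N^c]$.

Fix a tame sequence and drop the index $N$. Put $S=b+u$, so that $\{\varphi\ge h\}=\{\psi+S\ge h_*\}$.

Call $Q_z$ *rough* if $|S-S(z)|>\delta$ somewhere in $\widehat Q_z$. Then some edge of $\widehat Q_z$ has $|\nabla u|\ge c\delta/L$. Hence the union $\mathcal R$ of the rough boxes satisfies
$$|\mathcal R|\le CL^d(L/\delta)^2\mathcal E(u)\le CN^{d-3/2}.\tag{6}$$

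Suppose that $z\in B_{5R}$, that $Q_z$ is not rough, and that $S(z)\ge\varepsilon_N$. We then say that $Q_z$ is *owned* by the cluster containing its long vertices. By Lemma 5(d) this is well defined, and neighbouring owned boxes have the same owner. The *territory* $\mathsf T(\mathcal C)$ is the union of the boxes owned by $\mathcal C$. For $x\in B_{4R}$, Lemma 5 gives three properties.

- **(P1)** If $x\in\mathsf T(\mathcal C)$ has a neighbour $x'\notin\mathsf T(\mathcal C)\cup\mathcal R$, then $S(x),S(x')\in[0,2\varepsilon_N]$.
- **(P2)** If $x\notin\mathcal R$ and $S(x)\ge2\varepsilon_N$, then $x$ lies in some territory.
- **(P3)** If $x\in\mathcal C\setminus\mathcal R$ is long, then $x\in\mathsf T(\mathcal C)$ or $|S(x)|\le2\varepsilon_N$.

For (P1), note that the box $Q_{z'}$ containing $x'$ is neither rough nor owned, so $S(z')<\varepsilon_N$.

Write $\partial W$ for the edge boundary of a set $W$.

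**Lemma 6.** There is a set $W$ with $|\partial W|\le CN^{d-1}$ and $|W|\le CN^d$ that contains the territory and the long vertices of every finite cluster meeting $B_{2R}$.

*Proof.* Sobolev's inequality gives $|\{|u|>|b|/4\}|\le CN^d$. By the coarea formula and Cauchy–Schwarz,
$$\int_{|b|/4}^{|b|/2}|\partial\{|u|>\tau\}|\,d\tau\le CN^{d/2}\mathcal E(u)^{1/2}\le CN^{d-1}.$$
So for some $\tau$ in this range, the finite set $W_0=\{|u|>\tau\}$ has $|\partial W_0|\le CN^{d-1}$. For large $N$ it contains $\{|S|\le2\varepsilon_N\}$.

Let $W$ be the union of $W_0$, $\mathcal R$ and the territories in question. These territories lie in $B_{4R}$ because $\varphi\in\Omega_N$, so $W$ is finite. By (P1), no edge leaves $W$ from one of them. Hence
$$|\partial W|\le|\partial W_0|+2d|\mathcal R|\le CN^{d-1}.$$
The isoperimetric inequality bounds $|W|$, and (P3) shows that $W$ contains the required long vertices. ∎

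## 4. Compactness

**Proposition 7.** Let $\varphi_N$ be $t$-tame and let $y_N\in B_R$. Along a subsequence, $X_N$ evaluated at $\varphi_N(y_N+\cdot)$ converges to an admissible triple $(f,\rho_\infty,F)$ with $I(f)\le t$. Moreover $u_N(y_N+\cdot)^N\to f$ in $L^2_{\rm loc}$, and its difference quotients of step $1/N$ converge weakly in $L^2$ to $\nabla f$.

*Proof.* All rescalings are centered at $y_N$, and we pass to subsequences freely. A bounded rescaled window corresponds to a subset of $B_{2R}$ for large $N$.

*The field.* The functions $u^N$ are bounded in $L^{2^*}$. Their difference quotients have squared $L^2$ norm $2dN^{2-d}\mathcal E(u)$. By the discrete Rellich theorem, $u^N\to f\in\mathcal D$ in $L^2_{\rm loc}$ and a.e. The difference quotients converge weakly, so $I(f)\le t$. By Lemma 5(a), the average of $\psi^N$ over any fixed cube is $O(\varepsilon_N+L^2/N)$. Hence $\varphi^N\to f$. Put $s=b+f$ and $\bar s=\min\{s_+,1\}$.

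*The clusters.* The quantities $\|\mathbf 1^N_{\mathcal C}\|+\|\mathbf 1^N_{\mathsf T(\mathcal C)}\|$ sum to at most $2$ over all clusters. List the finite clusters as $\mathcal C_1,\mathcal C_2,\dots$ in decreasing order of this quantity, padding with empty sets if necessary. The quantity is at most $2/i$ for $\mathcal C_i$.

We may assume that $\mathbf 1^N_{\mathcal C_i}\to\rho_i$ for all $i\in\{\infty,1,2,\dots\}$. The bound $2/i$ then shows that the third coordinate of $X_N$ converges to $F=\{0,\rho_1,\rho_2,\dots\}$.

*The chambers.* Define
$$w_i=\min\{(S-2\varepsilon_N)_+,1\}\,\mathbf 1_{\mathsf T(\mathcal C_i)} .$$
Consider an edge in $B_{4R}$ that does not touch $\mathcal R$. By (P1), either both its ends lie in one territory, or every $w_i$ vanishes at both ends. Thus, for every edge $e$ in $B_{4R}$,
$$\sum_i|\nabla w_i(e)|\le|\nabla u(e)|+2\cdot\mathbf 1\{e\text{ touches }\mathcal R\}.\tag{7}$$
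After rescaling to difference quotients, the first term on the right is bounded in $L^2$. By (6), the second has $L^1$ norm at most $CN^{1-d}|\mathcal R|\to0$. In particular $\sum_i\|w_i^N\|_{BV(K)}\le C_K$ for every dyadic cube $K$.

We may therefore assume that $w_i^N\to\bar w_i$ in $L^1_{\rm loc}$ and a.e. By (7), $\nabla\bar w_i\in L^2$. The sets $U_i=\{\bar w_i>0\}$ are disjoint, and $\bar w_i=\bar s\mathbf 1_{U_i}$. Since
$$s\mathbf 1_{U_i}=\bar w_i\max\{s,1\}\in W^{1,1}_{\rm loc},$$
each $U_i$ is a chamber.

We check that these chambers cover $\{s>0\}$. By (P2) and (6), $\sum_iw_i^N\to\bar s$ in $L^1_{\rm loc}$. For $j<i<\infty$, the set $\{w_i^N\ne0\}\cap K$ has measure at most $C_K/j$. Hölder's inequality and the embedding $BV(K)\subset L^{d/(d-1)}(K)$ give
$$\sum_{j<i<\infty}\|w_i^N\|_{L^1(K)}\le C_Kj^{-1/d}\sum_i\|w_i^N\|_{BV(K)}\le C'_Kj^{-1/d}.$$
Hence $\sum_i\bar w_i=\bar s$, as required.

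*The densities.* Let $\lambda(x)$ be the proportion of long vertices in the $L$-box containing $x$. By Lemma 5(b), (6) and (F2), we may assume that a.e.
$$\limsup\lambda^N\le\vartheta(s),\qquad\text{and}\qquad\lambda^N\to\vartheta(s)\ \text{ on }\{s\ne0\}.$$
Averaging over $L$-boxes does not change weak-\* limits. Each $\mathcal C_i$ has at most $(2L)^d$ vertices that are not long. Therefore $\sum_i\rho_i\le\vartheta(s)$.

All long vertices of $\mathsf T(\mathcal C_i)$ belong to $\mathcal C_i$, and $\mathbf 1^N_{\mathsf T(\mathcal C_i)}\to1$ a.e. on $U_i$. Therefore $\rho_i\ge\vartheta(s)$ on $U_i$. This proves (A1).

Finally, Fatou's lemma and Lemma 6 give $\sum_{i<\infty}|U_i|\le\liminf N^{-d}|W|<\infty$. If $h>h_*$, then $\mathcal C_\infty$ is empty on $\Omega_N$. This proves (A2). ∎

## 5. The large deviation principle

**Proposition 8.** If $O$ is a neighbourhood of an admissible triple $(f,\rho_\infty,F)$, then
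$$\liminf_N N^{2-d}\log\mathbb P[X_N\in O]\ge-I(f).$$

*Proof.* Let $\mathcal I=\{1,\dots,k\}$, with the index $\infty$ added if $b>0$. A *template* is a family of nonnegative Lipschitz functions $g_j$, $j\in\mathcal I\cup\{-\}$, whose positivity sets are pairwise disjoint. We also require that the *outer* function equals $|b|$ outside a compact set. The outer function is $g_\infty$ if $b>0$ and $g_-$ if $b<0$.

A template defines an admissible triple through
$$b+f=\sum_{i\in\mathcal I}g_i-g_-,\qquad\rho_i=\vartheta_0(g_i),$$
with all other densities equal to zero.

**Step 1: reduction to templates.** We approximate the given triple by templates, with convergence of $I$. Put $g_i=s\mathbf 1_{U_i}$ and $g_-=\max\{-s,0\}$. By (A2), $\sum_{k<i<\infty}g_i\to0$ in $\mathcal D$ as $k\to\infty$. Also $\|\rho_i\|\to0$. So we may assume that $g_i=\rho_i=0$ for $k<i<\infty$.

Each $g_j$ differs by an element of $\mathcal D$ from a constant. This constant is $|b|$ for the outer function and $0$ for the others. Choose nonnegative Lipschitz functions $g_j^m$, equal to that constant outside a compact set, with $g_j^m-g_j\to0$ in $\mathcal D$ and a.e.

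Fix a large open cube $\Lambda$ and a smooth cutoff $\zeta\ge0$ equal to $1$ on $\Lambda$. The functions
$$\tilde g_j=\Big(g_j^m-\sum_{l\ne j}g_l^m-\eta\zeta\Big)_+$$
form a template. Let $m\to\infty$ and then $\eta\downarrow0$. Then:

- $\tilde g_j-g_j\to0$ in $\mathcal D$;
- $\vartheta_0(\tilde g_i)\to\vartheta_0(g_i)=\rho_i\mathbf 1_{s\ne0}$ in $L^1(\Lambda)$;
- the open set $Z=\Lambda\cap\{\max_jg_j^m<\eta\}$ converges in measure to $\Lambda\cap\{s=0\}$.

If $\vartheta(0)=0$ we are done, since $\Lambda$ is arbitrarily large.

Suppose that $\vartheta(0)>0$. The functions $\rho_i\mathbf 1_{Z\cap\{s=0\}}/\vartheta(0)$, $i\in\mathcal I$, have sum at most $1$. They can therefore be approximated in $\mathcal M$ by indicators of pairwise disjoint finite unions of closed cubes in $Z$. All $\tilde g_j$ vanish on $Z$. Add to $\tilde g_i$ a tiny Lipschitz bump that is positive exactly on the interiors of its cubes. By the right-continuity of $\vartheta$ at $0$, this supplies the missing density at arbitrarily small cost in $I$.

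**Step 2: connecting and insulating.** Fix a template and $\eta>0$. Discard the indices $i\in\mathcal I$ with $g_i\equiv0$. Let $\Lambda$ be an open cube outside which all $g_j$ are constant.

For $i\in\mathcal I$, let $A_i$ be a nonempty finite union of disjoint closed cubes in $\Lambda\cap\{g_i>0\}$ that covers this set up to measure $\eta$. If $b>0$, add $\Lambda^c$ to $A_\infty$. Since $d\ge3$, there are finite unions of segments $\Gamma_i$ such that the sets $A_i\cup\Gamma_i$ are connected and pairwise disjoint.

Segments have zero capacity. So there are Lipschitz functions $\chi_i:\mathbb R^d\to[0,1]$, equal to $1$ on $\Gamma_i$, with $I(\chi_i)<\eta$. We choose their supports compact, pairwise disjoint, and of measure less than $\eta$. We also make the support of $\chi_i$ disjoint from $A_j\cup\Gamma_j$ for $j\ne i$. Put
$$g_i'=\max\Big\{g_i\prod_{j\in\mathcal I\setminus\{i\}}(1-2\chi_j)_+,\ (2\chi_i-1)_+\Big\},\qquad g_-'=g_-\prod_{j\in\mathcal I}(1-2\chi_j)_+ .$$
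This is again a template. The open set $V_i=\{g_i'>0\}$ contains $A_i\cup\Gamma_i$, and $|V_i\setminus A_i|\le2\eta$.

Let $\zeta\geq0$ be a smooth cutoff equal to $1$ on $\Lambda$ and on the supports of all $\chi_i$. Set
$$s'=b+f'=\sum_{i\in\mathcal I}g_i'-g_-'-\eta'\zeta .$$
For sufficiently small $\eta'=\eta'(\eta)>0$ the following hold.

- $s'$ is bounded below by a positive constant on each $A_i\cup\Gamma_i$.
- The closed set $P=\{s'\ge-\eta'/2\}$ lies in $\bigcup_iV_i$. Its pieces $P\cap V_i$ are closed, and compact for $i<\infty$. So they are at positive distance from each other.
- As $\eta\to0$, we have $f'\to f$ in $\mathcal D$ and $\vartheta(s')\mathbf 1_{A_i}\to\rho_i$ in $L^1_{\rm loc}$.

**Step 3: shifting the field.** Let $u(x)=f'(x/N)$. Since $f'$ is Lipschitz with compact support, $\mathcal E(u)/(2N^{d-2})\to I(f')$. No box is rough, because $L/N=o(\delta)$.

By Lemma 5 and (4), a free field $\psi$ satisfies $\psi\in\mathcal G_N$ and $\psi+u\in\Omega_N$ with probability tending to one. Consider the clusters of $\{\psi+u\ge h\}$ on this event.

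The boxes with $z\in B_{5R}$ whose closure $z+[0,L]^d$ meets $N(A_i\cup\Gamma_i)$ are all owned, and they form a connected family. So they have a common owner $\mathcal C^i$. By Lemma 5(c), all long vertices in $B_{4R}$ lie in $NP$. Thus, for $i<\infty$, the cluster $\mathcal C^i$ is finite and lies in $N(P\cap V_i)$. If $b>0$, the cluster $\mathcal C^\infty$ meets $B_{2R}$ and has diameter at least $R$, so it is the infinite cluster.

By Lemma 5(b), $\mathcal C^i$ has limiting density $\vartheta(s')$ on $A_i$. The long vertices of $B_{4R}$ outside $\bigcup_iNA_i$ have rescaled volume $O(\eta)$. All clusters not yet accounted for have vanishing rescaled volume in each bounded window.

Hence $X_N(\psi+u)\in O$ when $\eta$ is small and $N$ is large. Apply (5) and let $\eta\to0$. ∎

**Proof of Theorem 2.** Proposition 8 is the lower bound.

For the upper bound, let $A$ be closed and suppose that $\limsup N^{2-d}\log\mathbb P[X_N\in A]=-t>-\infty$. By (T) and Proposition 7, $A$ contains an admissible triple with $I(f)\le t$. So $\inf_AJ\le t$.

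To see that $J$ is good, let $J(x_k)\le t$ for all $k$. By Proposition 8, there are $N_k\to\infty$ such that $X_{N_k}$ is within distance $1/k$ of $x_k$ with probability at least $e^{-(t+1/k)N_k^{d-2}}$. By (T) and Proposition 7, a subsequence of $(x_k)$ converges to a point with $J\le t$. ∎

**Proof of Corollary 3.** For large $N$, the set $\mathcal A_N\cap B_N$ contains $\mathcal C_\infty\cap B_N$ and consists of long vertices.

*Upper bound.* Suppose the upper limit is $-t>-\infty$. By (T) and Proposition 7, there is an admissible triple with $I(f)\le t$ and $2^{-d}\int_{[-1,1]^d}\rho_\infty\le1-\nu$. Put
$$\phi=(b-s\mathbf 1_{U_\infty})_+ .$$
Since $|U_\infty^c|<\infty$, we have $\phi\in\mathcal D$. Also $I(\phi)\le I(f)$ and $\vartheta_0(b-\phi)\le\rho_\infty$. So the minimum is at most $t$. It is attained, because $\vartheta_0$ is lower semicontinuous.

*Lower bound.* Let $\phi$ satisfy the constraint. Let $\zeta$ be a smooth cutoff equal to $1$ on $[-1,1]^d$, and let $\phi'=\phi+\eta\zeta$. On that cube $\vartheta(b-\phi')\le\vartheta_0(b-\phi)$. By (F2), the inequality is strict wherever the right side is positive. As $\nu<1$, it follows that
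$$2^{-d}\int_{[-1,1]^d}\vartheta(b-\phi')<1-\nu .$$
By upper semicontinuity, this persists when $\phi'$ is replaced by a close enough approximation in $C_c^\infty$. Take $u=-\phi'(\cdot/N)$ and $\psi\in\mathcal G_N$. By Lemma 5(b), fewer than $(1-\nu)|B_N|$ vertices of $B_N$ are long in $\{\psi+u\ge h\}$ for large $N$. Apply (5) and let $\phi'\to\phi$. ∎

The same function $\phi$ recovers the disconnection upper bound of [N18]. If the blow-up of a compact set $A$ is disconnected, then $\rho_\infty=0$ on $\mathring A$. Hence $\phi=b$ there, and $I(f)$ is at least $b^2/(2d)$ times the Brownian capacity of $\mathring A$.

## 6. The Wulff droplet

**Lemma 9.** Let $(f,\rho_\infty,F)$ be admissible and let $\rho\in F$. Then
$$I(f)\ge\kappa\Big(\int\rho\Big)^{(d-2)/d}.$$
If $\int\rho=1$ and $I(f)=\kappa$, then $(f,\rho)$ is a translate of an optimal droplet.

*Proof.* We may assume that $\rho=\rho_i\ne0$. Put
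$$g=s\mathbf 1_{U_i},\qquad E=U_i\cup\{s=0\},\qquad p=(g-f)/b .$$
The set $E$ has finite measure, and $g,p\in\mathcal D$. We have $p=1$ on $E$ and $g=0$ off $E$. By (A1), $\rho\le\vartheta(g)\mathbf 1_E$. Since $\nabla g=\mathbf 1_{U_i}\nabla f$, we have $I(f)=b^2I(p)+I(g)$.

Choose $r$ with $|\mathbb B_r|=|E|$. Then $|p|^*\ge1$ on $\mathbb B_r$, and $g^*\in H_0^1(\mathbb B_r)$. Recall that $p_r$ is the unique minimizer of $I$ among functions in $\mathcal D$ that are at least $1$ on $\mathbb B_r$. By (F4) and scaling in (1),
$$I(f)\ge b^2I(p_r)+I(g^*)\ge\kappa\Big(\int_{\mathbb B_r}\vartheta(g^*)\Big)^{(d-2)/d}\ge\kappa\Big(\int\rho\Big)^{(d-2)/d}.$$

Suppose that equality holds throughout. Then $|p|^*=p_r$, and almost all superlevel sets of $|p|$ are balls. So $\{|p|\ge1\}$ is a ball of radius $r$, and it equals $E$ up to a null set. Translate so that $E=\mathbb B_r$. Then $p=p_r$ by uniqueness, and $\rho=\vartheta(g)\mathbf 1_{\mathbb B_r}$.

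It remains to show that $g=g^*$. We may assume $g\ne0$. A rescaling of $g^*$ minimizes (1). Adding a nonnegative test function cannot decrease the denominator in (1), so it cannot decrease $I(g^*)$. Hence $g^*$ is superharmonic in $\mathbb B_r$.

It follows that $g^*>0$ in $\mathbb B_r$, and that $-\tau^{d-1}(g^*)'(\tau)$ is nondecreasing in the radius $\tau$. Thus $\nabla g^*\neq0$ a.e. on $\{0<g^*<\operatorname{ess\,sup}g\}$. By (F4), $g$ is a translate of $g^*$. Since $g$ vanishes outside $\mathbb B_r$, we get $g=g^*$. ∎

**Proof of Theorem 1.** Recall that $n=N^d$.

*Lower bound.* Rescale a minimizer of (1) to a function $g$ on $\mathbb B_r$ with $\int_{\mathbb B_r}\vartheta(g)=1+\eta$. Define $(f,\rho_1)$ by formula (2). This pair is part of an admissible triple: take $U_1=\{g>0\}$ and, if $b>0$, take $U_\infty=\{|x|>r\}$. Moreover $I(f)=\kappa(1+\eta)^{(d-2)/d}$.

The condition that some element of $F$ has mass greater than $1$ in $[-r,r]^d$ is open. By Proposition 8, with probability at least $e^{-(I(f)+o(1))N^{d-2}}$, some finite cluster with at least $n$ vertices meets $B_{rN+1}$. By translation invariance, requiring it to contain the origin costs at most a factor $CN^d$. Let $\eta\to0$.

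*Upper bound and shape.* We prove the following claim by concentration-compactness [L84].

**Claim.** Let $\varphi_N$ be $t$-tame with $t\le\kappa$ and $n\le|\mathcal C_o|<\infty$. Then $t=\kappa$. Along a subsequence, $|\mathcal C_o|/n\to1$ and $(\varphi(y+\cdot)^N,\mathbf 1^N_{\mathcal C_o-y})$ converges to an optimal droplet for suitable $y=y_N$.

All vertices of $\mathcal C_o$ are long, so $\mathcal C_o\subset W\cap B_R$, with $W$ as in Lemma 6. Tile $\mathbb Z^d$ by cubes $K$ of side $\lceil N\rceil$. The isoperimetric inequality in a cube gives
$$\sum_K|W\cap K|^{(d-1)/d}\le C\big(|\partial W|+|W|/N\big)\le CN^{d-1}.$$
Let $m_1\ge m_2\ge\dots$ be the values of $|\mathcal C_o\cap K|/n$. Then $\sum_jm_j^{(d-1)/d}\le C$ and $m_j\le C/j$. Hence
$$\sum_{j>k}m_j\le Ck^{-1/d}.\tag{8}$$

Choose a point $y^j$ of $\mathcal C_o$ in the $j$-th cube, or put $y^j=0$ if $m_j=0$. Along a subsequence, $|\mathcal C_o|/n\to m\in[1,\infty)$, and each $|y^j-y^l|/N$ converges in $[0,\infty]$. Call $j$ and $l$ equivalent if this limit is finite, and keep one index from each class.

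Apply Proposition 7 around each retained $y^j$, using a diagonal subsequence. We obtain admissible triples with fields $f^j$. We may also assume that $\mathbf 1^N_{\mathcal C_o-y^j}\to\rho^j$, and $\rho^j$ then belongs to the third coordinate of the $j$-th triple.

Bounded windows around different retained points are eventually disjoint. So $\sum_jI(f^j)\le t$ by weak lower semicontinuity, and $\sum_j\int\rho^j=m$ by (8). Lemma 9 now gives
$$\kappa\ge t\ge\sum_jI(f^j)\ge\kappa\sum_j\Big(\int\rho^j\Big)^{(d-2)/d}\ge\kappa\,m^{(d-2)/d}\ge\kappa .$$
All these inequalities are equalities. Thus $t=\kappa$ and $m=1$. By strict concavity, exactly one $\rho^j$ is nonzero. By Lemma 9, $(f^j,\rho^j)$ is an optimal droplet centered at some $x\in\mathbb R^d$. Take $y=y^j+\lfloor Nx\rfloor$. Convergence survives this shift, by the $L^2_{\rm loc}$ convergence in Proposition 7 and by Lemma 5(a). This proves the claim.

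By (T), the claim gives the upper bound in Theorem 1.

Finally, let $A_n$ be the event that $n\le|\mathcal C_o|<\infty$ but the shape conclusion fails. By the claim, no $\kappa$-tame sequence lies in these events. So (T) gives $\limsup N^{2-d}\log\mathbb P[A_n]<-\kappa$. Dividing by the lower bound completes the proof. ∎

## 7. Capacity in dimension three

Let $d=3$. A cluster of large capacity can be thin, so the upper bound needs an additional argument. We combine (3) with the decomposition into local and harmonic parts used in [S15]. The two-step improvement at polylogarithmic scales follows an idea of [GRS22]. Our defects are close to the bad boxes of [PS22].

In this section $L$ is a free parameter, and $Q_z,\widehat Q_z$ are defined from it as before. Call $z\in L\mathbb Z^3$ an *$L$-defect* of $\omega$ if some component of $\omega\cap\widehat Q_z$ contains a path from $Q_z$ to sup-distance $5L$ from $z$, but misses one of the six boxes adjacent to $Q_z$. Put
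$$\pi_\varepsilon(L)=\sup_{|\alpha-h_*|\ge\varepsilon}\mathbb P\big[0\text{ is an $L$-defect of }\{\varphi\ge\alpha\}\big].$$

By (F1), after decreasing $\gamma$, we have $\pi_\varepsilon(L)\le e^{-L^\gamma}$ for large $L$. Indeed, for $\alpha>h_*$ such a path is unlikely. For $\alpha<h_*$, with high probability each adjacent box meets the infinite cluster and uniqueness holds with $r=5L$.

A *shell* around $z_0\in L\mathbb Z^3$ is a set $\{z\in L\mathbb Z^3:|z-z_0|_\infty=jL\}$. Shells are nearest-neighbour connected in $L\mathbb Z^3$. The uniform probability measures on two boxes in shells $j$ and $j'$ have mutual Green energy at most $C/(L(1+|j-j'|))$. Therefore
$$\text{a union of $k\ge2$ boxes in distinct shells around $z_0$ has capacity at least }ckL/\log k.\tag{9}$$

**Lemma 10.** Fix $\varepsilon>0$ and $q\geq1$. Let $T$ be large, let $(\log T)^2\le\ell\le L\le T$, and assume that $\pi_\varepsilon(L)\le e^{-\ell}$. Let $|\alpha-h_*|>2\varepsilon$. With probability at least $1-2e^{-T}$, one can discard at most $CT/\ell$ of the $L$-defects of $\{\varphi\ge\alpha\}$ in $B_{T^q}$ so that the union $\Sigma'$ of the boxes of the remaining ones satisfies
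$${\rm cap}(\Sigma')\le\frac{2T}{(|\alpha-h_*|-2\varepsilon)^2}.$$
The constants do not depend on $\alpha$.

*Proof.* Let $H_zv$ be the harmonic extension of $v$ into $\Lambda_z=B(z,40L)$ from outside. Let $\beta=c_0\sqrt{\ell/L}$, where $c_0\le\varepsilon$ is a small constant.

On $B(z,20L)$ the variance of $H_z\varphi$ is at most $C/L$. Let $\mathcal G$ be the set of $\psi$ such that $|H_z\psi|\le\beta$ on $B(z,20L)$ for all $z\in L\mathbb Z^3\cap B_{T^q}$. A union bound gives $\mathbb P[\mathcal G]\ge\frac12$.

Call $z$ *calm* if $|H_z\varphi-m|\le2\beta$ on $B(z,20L)$ for some constant $m$ with $|\alpha-m-h_*|\ge\varepsilon$. This depends only on the field outside $\Lambda_z$. We claim that, given that field, a calm $z$ is a defect with probability at most $e^{-\ell/4}$.

Fix such an $m$, and let $\varphi^z$ be the zero-boundary free field in $\Lambda_z$. Let $\Pi(\xi)$ be the probability that $z$ is a defect of $\{\varphi^z+\xi\ge\alpha-m\}$. If $\xi$ is the harmonic part of an independent free field, the mean of $\Pi(\xi)$ is at most $e^{-\ell}$. So some harmonic $\xi'$ satisfies $|\xi'|\le\beta$ on $B(z,20L)$ and $\Pi(\xi')\le2e^{-\ell}$.

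Use the gradient estimate for harmonic functions and a cutoff. They show that $H_z\varphi-m-\xi'$ agrees on $\widehat Q_z$ with a function supported in $\Lambda_z$ of energy at most $C\beta^2L\le\ell/4$. Inequality (4) for $\varphi^z$ gives
$$\Pi(H_z\varphi-m)\le e^{\ell/8}(2e^{-\ell})^{1/2}\le e^{-\ell/4},$$
which proves the claim.

By the Markov property, $k$ given points at mutual distance at least $100L$ are all calm defects with probability at most $e^{-k\ell/4}$. There are at most $(CT^{3q})^k\le e^{k\ell/8}$ choices of these points. Take $k=\lceil8T/\ell\rceil$. Then, outside an event of probability $e^{-T}$, there are at most $CT/\ell$ calm defects. Discard them.

By (3), outside another event of probability $e^{-T}$, we have $\varphi=\psi+u$ with $\psi\in\mathcal G$ and $\mathcal E(u)\le2T$. Let $\mathcal E_z(u)$ be the energy of $u$ on the edges touching $\Lambda_z$. Harmonic extension does not increase this energy. The mean value inequality for the gradient of $H_zu$ therefore gives
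$$|H_zu-H_zu(z)|\le C(\mathcal E_z(u)/L)^{1/2}\quad\text{on }B(z,20L).$$
Since $\sum_z\mathcal E_z(u)\le CT$, the right side exceeds $\beta$ for at most $CT/\ell$ points $z$. Discard these too.

At a remaining defect, $H_z\varphi$ is within $2\beta$ of $m=H_zu(z)$ on $B(z,20L)$, yet $z$ is not calm. Therefore
$$|H_zu-(\alpha-h_*)|\le2\varepsilon\quad\text{on }Q_z .$$
Let $e$ be the equilibrium measure of $\Sigma'$. Form a measure $\tilde e$ by moving the mass in each $Q_z$ along a random walk until it exits $\Lambda_z$. By superharmonicity $G\tilde e\le Ge$, so $\langle\tilde e,G\tilde e\rangle\le{\rm cap}(\Sigma')$. Hence
$$(|\alpha-h_*|-2\varepsilon)\,{\rm cap}(\Sigma')\le|\langle\tilde e,u\rangle|\le\sqrt{2T\,{\rm cap}(\Sigma')},$$
which is the stated bound. ∎

**Lemma 11.** For every $\varepsilon>0$ there is $A$ such that $\pi_{3\varepsilon}(M)\le\exp(-M/(\log M)^A)$ for large $M$.

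*Proof.* Apply Lemma 10 with $L=\lceil(\log M)^{2/\gamma}\rceil$, $\ell=L^\gamma$, $T=M/L^2$ and $q=2$.

Suppose that $0$ is an $M$-defect, with component $\mathcal K$. Consider the shells of $L\mathbb Z^3$ around the $L$-box where the path starts. At least $cM/L$ shells of radius at most $3M$ contain both a box meeting $\mathcal K$ and a box inside the missed $M$-box. Each such shell is connected, so it contains a box that meets $\mathcal K$ and has a neighbour that does not. That box gives an $L$-defect.

After discarding $CT/\ell=o(M/L)$ defects, (9) leaves capacity at least $cM/\log M$. This exceeds $2T/\varepsilon^2$. So an $M$-defect has probability at most $2e^{-T}$, uniformly in $|\alpha-h_*|\ge3\varepsilon$. ∎

**Proof of Theorem 4.** *Upper bound.* Fix a small $\varepsilon>0$ and put
$$T=\tfrac12(|b|-2\varepsilon)^2(1-\varepsilon)t,\qquad L=\lceil(\log t)^3\rceil,\qquad\ell=L/(\log L)^A .$$
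By Lemma 11, for a suitable $A$ these parameters satisfy the hypotheses of Lemma 10. By (F1), choose $q$ so that a finite $\mathcal C_o$ leaves $B_{T^q/2}$ with probability at most $e^{-T}$.

Suppose that $\mathcal C_o\subset B_{T^q/2}$, that ${\rm cap}(\mathcal C_o)\ge t$, and that the conclusion of Lemma 10 holds with $\alpha=h$. We derive a contradiction for large $t$.

Let $\Sigma$ be the union of the $L$-boxes meeting $\mathcal C_o$. It is connected and has diameter at least $ct$. Its equilibrium measure $e_\Sigma$ is carried by the boxes that have a neighbour outside $\Sigma$, and all of these are defects. We claim that each box of $\Sigma$ satisfies
$$e_\Sigma(Q_z)\le CL(\log t)^{-c}.\tag{10}$$

For $1\le j\le c\log t$, the set $\Sigma$ has a box in each of the first $4^j$ shells around $z$. By (9) these boxes have capacity at least $c4^jL/j$. By the last-exit formula, a walk started in $B(z,2\cdot4^jL)$ hits them before leaving $B(z,4^{j+1}L)$ with probability at least $c/j$. So a walk started in $B(z,3L)$ avoids $\Sigma$ with probability at most
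$$\prod_{j\le c\log t}(1-c/j)\le C(\log t)^{-c}.$$
The capacity of $Q_z$ relative to $B(z,2L)$ is at most $CL$. The strong Markov property now gives (10).

By (10), the discarded defects carry $e_\Sigma$-mass at most $Ct(\log L)^A(\log t)^{-c}=o(t)$. The other defects carry mass at most ${\rm cap}(\Sigma')\le(1-\varepsilon)t$. So ${\rm cap}(\Sigma)<t$, a contradiction.

The probability in Theorem 4 is therefore at most $3e^{-T}$. Let $\varepsilon\to0$.

*Lower bound.* Take $g=\eta(1-|x|)_+$ and $r=1$ in formula (2). As in Section 6, the resulting pair $(f,\rho)$ is part of an admissible triple, and $I(f)=\frac\pi3b^2+O(\eta^2)$. The density $\rho$ is continuous and positive in the open unit ball.

Suppose that finite sets $\mathcal C$ satisfy $\mathbf 1^N_{\mathcal C}\to\rho$. Let $\mu$ be a continuous probability density with compact support in that ball. The measures
$$\nu(x)=N^{-3}\mathbf 1_{\mathcal C}(x)\,(\mu/\rho)(x/N)$$
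have bounded rescaled densities that converge weakly to $\mu$. Since $G(0,x)\sim3/(2\pi|x|)$,
$$N\langle\nu,G\nu\rangle\to\frac3{2\pi}\iint\frac{\mu(x)\mu(y)}{|x-y|}\,dx\,dy .$$
The double integral can be made arbitrarily close to $1$. Hence $\liminf{\rm cap}(\mathcal C)/N\ge2\pi/3$.

Consequently, if $N$ is large and $\mathbf 1^N_{\mathcal C}$ lies in a small enough neighbourhood of $\rho$, then $\mathcal C$ meets $B_N$ and has capacity at least $(1-\eta)2\pi N/3$. Choose $N$ so that this quantity equals $t$. Proposition 8 and translation invariance give
$$\liminf_{t\to\infty}\frac1t\log\mathbb P\big[|\mathcal C_o|<\infty,\ {\rm cap}(\mathcal C_o)\ge t\big]\ge-\frac{3I(f)}{2\pi(1-\eta)} .$$
The right side tends to $-b^2/2$ as $\eta\to0$. ∎
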